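\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\wt}{wt}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ov}{\overline}
\newcommand{\uw}{{\underline{w}}}

\title{First extension groups of Verma modules and rank functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute $\Ext^1$ between any two Verma modules of $\mathfrak{sl}_n$, regular or singular.
The answer is given by functions on a grid, subject to four-term relations which are read off from the rank functions of two permutations.
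The largest dimension that occurs is of order $n^2$, whereas the largest value predicted by the Gabber-Joseph conjecture is of order $n\log n$.
For an arbitrary semisimple Lie algebra, we show that this prediction for $\Ext^1$ holds for all pairs exactly when every simple ideal has type $A_1$, $A_2$, $A_3$, $A_4$, $B_2$ or $G_2$.
\end{abstract}

\maketitle

\section{Introduction}
Verma modules are the basic building blocks of the category $\cO$.
The homomorphisms between them are classical, but the extension groups are still unknown in general.
A conjecture named after Gabber and Joseph~\cite{GJ} predicted that their dimensions are the coefficients of $R$-polynomials.
Boe~\cite{Boe} disproved it.
Our subject is the group $\Ext^1$.

Let $\mathfrak g$ be a complex semisimple Lie algebra with Weyl group $W$, simple reflections $S$ and longest element $w_0$.
Let $\lambda$ be a dominant integral weight with stabilizer $W_\lambda$.
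For $x\in W/W_\lambda$, write $M(x\lambda)$ for the Verma module of highest weight $x\lambda-\rho$.
The group $\Ext^1(M(x\lambda),M(y\lambda))$ vanishes unless $x\ge y$.
For regular $\lambda$, its predicted dimension is the absolute value $d_{y,x}$ of the coefficient of $q$ in $R_{y,x}(q)$.

For regular $\lambda$, Mazorchuk~\cite{Maz} computed this group when $y=e$.
Abe~\cite{Abe} determined its image $V_\lambda(x,y)$ in $\Ext^1(M(w_0\lambda),M(\lambda))$, which has dimension at most $d_{y,x}$.
Ko and Mazorchuk~\cite{KM} proved that one graded piece of $\Ext^1$ has dimension exactly $d_{y,x}$.
They also bounded the other pieces, settled the case of $\mathfrak{sl}_4$, and constructed families of additional first extensions in type $A$.
Related results are in \cite{Car,Mal}, and the second highest extension group is computed in \cite{BGL}.
To our knowledge, no formula for the whole of $\Ext^1$ has been proved or conjectured, even for $\mathfrak{sl}_n$.

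We give such a formula for $\mathfrak g=\mathfrak{sl}_n$.
Let $s_i=(i\ \,i+1)\in W=S_n$, and put
\[
I=\{0,n\}\cup\{i\mid s_i\lambda\ne\lambda\},\qquad \Gamma_I=I\times\{0,\dots,n\}.
\]
We call the first coordinate the row and the second the column.
The \emph{rank function} of $x\in W/W_\lambda$ is the function
\[
h_x(i,j)=\#\{a\le i\mid x(a)>j\}
\]
on $\Gamma_I$.
We have $x\ge y$ if and only if $h_x\ge h_y$.
Assume this and put $D=h_x-h_y$.
A \emph{rectangle} is a tuple $Q=(i,k;j,l)$ with $i\le k$ in $I$ and $0\le j\le l\le n$.
Put $m_x(Q)=\#\{a\mid i<a\le k,\ j<x(a)\le l\}$.
The \emph{weight} of $Q$ is
\begin{equation}\label{eq:wt}
\begin{split}
\wt(Q)&=h_x(i,l)+h_x(k,j)-h_y(i,j)-h_y(k,l)\\
&=D(i,j)+D(k,l)+m_x(Q)=D(i,l)+D(k,j)+m_y(Q).
\end{split}
\end{equation}
For $p\ge1$, let $F_p(x,y)$ be the space of functions $f\colon\{A\in\Gamma_I\mid D(A)<p\}\to\C$ which vanish on row $0$, row $n$ and column $n$, and which satisfy
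\begin{equation}\label{eq:rel}
f(i,j)+f(k,l)=f(i,l)+f(k,j)\qquad\text{whenever }\wt(i,k;j,l)<p.
\end{equation}
By \eqref{eq:wt}, all four corners of such a rectangle lie in the domain of $f$.

\begin{Theorem}\label{thm:main}
Let $\mathfrak g=\mathfrak{sl}_n$, let $\lambda$ be dominant integral, and let $x\ge y$.
\begin{enumerate}
\item There is an isomorphism
\[
\Ext^1(M(x\lambda),M(y\lambda))\simeq\bigoplus_{p\ge1}F_p(x,y).
\]
\item For $x'\ge x\ge y\ge y'$, the natural map to $\Ext^1(M(x'\lambda),M(y'\lambda))$ is the restriction of functions.
\item Let $\lambda$ be regular, and grade the Verma modules as submodules of $M(\lambda)$. Then $F_p(x,y)$ is the graded piece of degree $2p$. In particular, $\dim F_1(x,y)=d_{y,x}$.
\end{enumerate}
\end{Theorem}

Part (2) with $(x',y')=(w_0,e)$ describes the space $V_\lambda(x,y)$.
Non-integral weights reduce to integral ones by \cite[Theorem~11]{Soe} and the K\"unneth formula.
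So the theorem covers every pair of Verma modules of $\mathfrak{sl}_n$.
It also tells us how large the group can be.

\begin{Theorem}\label{thm:size}
Let $\mathfrak g=\mathfrak{sl}_n$.
\begin{enumerate}
\item We always have $\dim\Ext^1(M(x\lambda),M(y\lambda))\le n(n-1)$.
\item If $\lambda$ is regular and $n=4r+2$ with $r\ge1$, then this dimension is at least $(r-1)^2$ for some $x,y$.
\item For all $x\ge y$ in $S_n$, we have $d_{y,x}\le(n+1)(\lceil\log_2(n+1)\rceil+1)$.
\end{enumerate}
\end{Theorem}

When $n$ is a power of $2$, there is a pair with $d_{y,x}=\frac12n\log_2n$ by \cite{ELPSW}.
Hence the maximum of $\dim\Ext^1$ has order $n^2$, and the maximum of $d_{y,x}$ has order $n\log n$.

Outside type $A$ we do not obtain a formula for $\Ext^1$.
We can, however, decide in all types whether the prediction is correct.

\begin{Theorem}\label{thm:GJ}
Let $\mathfrak g$ be semisimple and $\lambda$ regular.
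The equality
\[
\dim\Ext^1(M(x\lambda),M(y\lambda))=d_{y,x}
\]
holds for all $x\ge y$ if and only if every simple ideal of $\mathfrak g$ has type $A_1$, $A_2$, $A_3$, $A_4$, $B_2$ or $G_2$.
\end{Theorem}

The cases of rank two and of $A_3$, and the existence of counterexamples in type $A$, are already in \cite{KM}.

To prove Theorem~\ref{thm:main}, we describe the modules with a Verma flag as modules over a coinvariant algebra equipped with lattices.
Rank functions were used to study $M(\lambda)/M(y\lambda)$ in \cite{KMM1}.
Our lattices are modelled on the deformed Webster algebras of \cite{KS,KLSY} with one and two black strands.
Comparing an elementary exact category with $\cO$ through its projective objects follows the pattern of Soergel~\cite{Soe} and Fiebig~\cite{Fie}.

The paper is organized as follows.
Section~\ref{sec:pre} recalls Soergel's theory.
Section~\ref{sec:sys} introduces the lattices, and Section~\ref{sec:tr} constructs translation functors for them.
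Theorem~\ref{thm:main} is proved in Section~\ref{sec:ext}.
Theorems~\ref{thm:size} and~\ref{thm:GJ} are proved in Sections~\ref{sec:size} and~\ref{sec:GJ}.

\section{Preliminaries}\label{sec:pre}
Until Section~\ref{sec:GJ}, we take $\mathfrak g=\mathfrak{sl}_n$.
Let $C$ be the quotient of $\C[z_1,\dots,z_n]$ by the symmetric polynomials without constant term.
With $\lambda$ and $I$ as above, put $C_I=C^{W_\lambda}$.
For $i\le k$ in $I$, put
\[
\pi_{i,k}(t)=\prod_{i<a\le k}(t-z_a)\in C_I[t].
\]
The algebra $C_I$ is generated by the coefficients of the $\pi_{i,k}$ for consecutive elements $i<k$ of $I$.
The defining relation is that the product of these polynomials is $t^n$.

Let $\cO_\lambda$ be the block of $M(\lambda)$.
The translation functors $T_\rho^\lambda$ and $T_\lambda^\rho$ are exact and biadjoint.
The first sends $M(x\rho)$ to $M(x\lambda)$.
The second sends $M(x\lambda)$ to a module with a Verma flag in which each $M(w\rho)$, $w\in xW_\lambda$, occurs once.
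Let $\theta_s$ be the wall-crossing functor on $\cO_\rho$.
For a word $\uw=(r_1,\dots,r_m)$ in $S$, put
\[
P_\uw=T_\rho^\lambda\theta_{r_m}\cdots\theta_{r_1}M(\rho).
\]
Fix one reduced word for each element of $W$.
The sum $P$ of the corresponding modules $P_\uw$ is a projective generator of $\cO_\lambda$, and their classes span the rational Grothendieck group.

\begin{Theorem}[Soergel~\cite{Soe}]\label{thm:soergel}
There is a functor $\mathbb V$ from $\cO_\lambda$ to $C_I$-modules which is fully faithful on projective objects and satisfies
\[
\mathbb VP_\uw\simeq C\otimes_{C^{r_m}}\cdots\otimes_{C^{r_2}}C\otimes_{C^{r_1}}\C
\]
as $C_I$-modules.
\end{Theorem}

Putting $\deg z_a=2$ gives a grading of $\End(P)$.
For regular $\lambda$, it defines the graded version of $\cO_\lambda$ of \cite{BGS}.
Grade each Verma module as a submodule of $M(\lambda)$.
We say that an extension has degree $2p$ if it is graded after raising the degrees of its submodule by $2p$.
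By \cite[Corollary~11]{KM}, for regular $\lambda$ and any semisimple $\mathfrak g$,
\begin{equation}\label{eq:KM}
\text{the degree $2$ part of }\Ext^1(M(x\lambda),M(y\lambda))\text{ has dimension }d_{y,x}.
\end{equation}

\section{Systems of lattices}\label{sec:sys}
Let $M$ be a finite-dimensional $C_I$-module, with a $C_I[t]$-submodule $M_A\subset M[t]$ for each $A\in\Gamma_I$.
For $A,B\in\Gamma_I$, put
\[
M_{A,B}=M_A[t_2]\cap M_B[t_1]\subset M[t_1,t_2],
\]
where $M_A$ is written in the variable $t_1$ and $M_B$ in the variable $t_2$.
For $u\in M[t_1,t_2]$, put $\ov u=u(t,t)$.
Let $\ov M_{A,B}\subset M[t]$ be the image of $M_{A,B}$ under $u\mapsto\ov u$.
It is symmetric in $A$ and $B$.
We call $M$ a \emph{system} if the following conditions hold.
\begin{itemize}
\item[(L1)] $M_{(0,j)}=M_{(i,n)}=M[t]$, $M_{(n,j)}=t^{n-j}M[t]$ and $M_{(i,0)}=\pi_{0,i}M[t]$.
\item[(L2)] $\ov M_{(i,l),(k,j)}\subset\ov M_{(i,j),(k,l)}$ for every rectangle $(i,k;j,l)$.
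\end{itemize}
A morphism of systems is a $C_I$-linear map which preserves all the lattices.
Denote the resulting category by $\cL_I$.

For $x\in W/W_\lambda$, let $\Delta_x$ be the module $\C$ with the lattices $t^{h_x(A)}\C[t]$.
It is a system, since (L2) says that $m_x(Q)\ge0$.
The space $\Hom(\Delta_x,\Delta_y)$ is $\C$ if $x\ge y$, and is zero otherwise.

\begin{Lemma}\label{lem:basic}
Let $M$ be a system.
\begin{enumerate}
\item If $u\in M_{A,B}$ and $\ov u=0$, then $u\in(t_1-t_2)M_{A,B}$.
\item For $i\le k$ in $I$, we have $\pi_{i,k}M_{(i,j)}\subset M_{(k,j)}\subset M_{(i,j)}$.
\item We have $t^jM_{(i,j)}\subset\pi_{0,i}M[t]$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Multiplication by a polynomial which is monic in $t_2$ is injective on $(M[t_1]/M_A)[t_2]$, and likewise with the variables exchanged.
Applied to $t_1-t_2$, this gives (1).
It also shows that $\ov M_{A,B}=qM_A$ if $M_B=qM[t]$ with $q\in C_I[t]$ monic.
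Now (2) is (L2) for the rectangles $(i,k;0,j)$ and $(i,k;j,n)$, and (3) is (L2) for $(i,n;0,j)$.
\end{proof}

A sequence $0\to M'\to M\to M''\to0$ of systems is called \emph{exact} if it is exact on every $M_{A,B}$.
Taking $B$, or both $A$ and $B$, in row $0$, we see that it is then exact on every $M_A$ and on the underlying modules.
A morphism is called a \emph{deflation} if it is surjective on every $M_{A,B}$.

\begin{Lemma}\label{lem:exact}
The kernel of a deflation, with the induced lattices, is a system.
The exact sequences make $\cL_I$ an exact category.
\end{Lemma}
\begin{proof}
Let $M'$ be the kernel of a deflation $M\to M''$, and put $M'_A=M_A\cap M'[t]$.
Condition (L1) holds because the polynomials in it are monic.
The sequence $0\to M'_{A,B}\to M_{A,B}\to M''_{A,B}\to0$ is exact, and it stays exact modulo $t_1-t_2$.
By Lemma~\ref{lem:basic} (1), we get $\ov{M'}_{A,B}=\ov M_{A,B}\cap M'[t]$.
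This gives (L2).

By \cite[Appendix~A]{Kel}, it remains to consider compositions of deflations, pullbacks and pushouts.
A composition of deflations is a deflation.
The pullback of $M\to M''$ along $N\to M''$ is the kernel of the deflation $M\oplus N\to M''$, and its projection to $N$ is a deflation.
For the pushout along $M'\to N'$, put $N=(M\oplus N')/M'$ and let $N_A$ be the image of $M_A\oplus N'_A$.
Then $N_A\cap N'[t]=N'_A$, and $M_{A,B}\to M''_{A,B}$ is onto.
Hence $0\to N'_{A,B}\to N_{A,B}\to M''_{A,B}\to0$ is exact.
It follows that $N_{A,B}$ is the image of $M_{A,B}\oplus N'_{A,B}$, so $N$ is a system.
\end{proof}

A \emph{$\Delta$-flag} of a system is a finite filtration in this exact category whose factors are of the form $\Delta_x$.
Let $\cL_I^\Delta$ be the full subcategory of systems with a $\Delta$-flag.
It is closed under extensions.

\section{Translation functors}\label{sec:tr}
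Let $i<k$ be consecutive elements of $I$ with $m=k-i\ge2$.
Put $J=I\cup\{i+1\}$, $z=z_{i+1}$, $\pi=\pi_{i,k}$ and $\pi'=\pi_{i+1,k}$.
Then $\pi(t)=(t-z)\pi'(t)$ and $C_J=C_I[z]/(\pi(z))$.
Forgetting row $i+1$ gives an exact functor $\Res\colon\cL_J\to\cL_I$.

For a $C_I$-module $X$, put $\widetilde X=C_J\otimes_{C_I}X$.
Write $j^-=(i,j)$, $j^0=(i+1,j)$ and $j^+=(k,j)$.
For $M\in\cL_I$, let $N=\Ind M$ be the module $\widetilde M$ with the lattices
\[
N_A=\widetilde M_A\quad(A\in\Gamma_I),\qquad N_{j^0}=\widetilde M_{j^+}+(t-z)\widetilde M_{j^-}.
\]
Represent an element of $\widetilde M_{j^-}$ by a polynomial $u(z)\in M_{j^-}[z]$.
By Lemma~\ref{lem:basic} (2), $N_{j^0}\subset\widetilde M_{j^-}$ and $\pi(t)M_{j^-}\subset M_{j^+}$.
Division by $z-t$ therefore gives
\begin{equation}\label{eq:crit}
u\in N_{j^0}\iff u(t)\in M_{j^+}.
\end{equation}

\begin{Proposition}\label{prop:exact}
The module $\Ind M$ is a system, and $\Ind\colon\cL_I\to\cL_J$ is exact.
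\end{Proposition}
\begin{proof}
Condition (L1) is immediate.
Since $C_J$ is free over $C_I$, we have $N_{A,B}=\widetilde M_{A,B}$ for $A,B\in\Gamma_I$.
For $B\in\Gamma_I$, \eqref{eq:crit} gives
\begin{equation}\label{eq:one}
N_{j^0,B}=\widetilde M_{j^+,B}+(t_1-z)\widetilde M_{j^-,B}.
\end{equation}
Condition (L2) is inherited if both rows of the rectangle are in $I$, and it is trivial if both are $i+1$.
Suppose that the rows are $i+1$ and $r\in I$.
Then $r\le i$ or $r\ge k$.
By \eqref{eq:one}, the condition follows from (L2) for $M$, applied with the rows $i,r$ and with the rows $k,r$.

Let $\phi\colon M\to M''$ be a deflation with kernel $M'$, and put $N''=\Ind M''$.
By freeness and \eqref{eq:crit}, $\Ind M'$ carries the lattices induced from $N$.
So we only have to show that $N_{A,B}\to N''_{A,B}$ is onto.
If $A$ or $B$ lies in $\Gamma_I$, this follows from the formulas above.

Let $A=j^0$ and $B=l^0$, where we may assume $j\le l$.
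Abbreviate $M_{j^+,l^-}$ to $M_{+-}$, and similarly for the other signs.
By \eqref{eq:crit}, $N_{A,B}$ consists of the classes of those $u(z)\in M_{--}[z]$ with
\[
u(t_1)\in M_{+-},\qquad u(t_2)\in M_{-+}.
\]
Let $u''(z)$ be such a polynomial for $M''$.
Lift $u''(t_1)$ to $a\in M_{+-}$.
By (L2) for $(i,k;j,l)$, there is $b\in M_{-+}$ with $\ov b=\ov a$.
Then $u''(t_2)-\phi(b)$ vanishes at $t_1=t_2$, so it lies in $(t_1-t_2)M''_{-+}$ by Lemma~\ref{lem:basic} (1).
After changing $b$ by an element of $(t_1-t_2)M_{-+}$, we may assume $\phi(b)=u''(t_2)$.
By the same lemma,
\[
u(z)=b+(z-t_2)\frac{a-b}{t_1-t_2}
\]
lies in $M_{--}[z]$.
It satisfies $u(t_1)=a$ and $u(t_2)=b$, so it defines an element of $N_{A,B}$.
The difference $u''-\phi(u)$ vanishes at $z=t_1$ and at $z=t_2$.
Hence it lies in $(z-t_1)(z-t_2)M''_{--}[z]$, and such elements lift to $N_{A,B}$.
\end{proof}

\begin{Proposition}\label{prop:adj}
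The functor $\Ind$ is both left and right adjoint to $\Res$.
\end{Proposition}
\begin{proof}
Let $M\in\cL_I$ and $L\in\cL_J$.
By Lemma~\ref{lem:basic} (2), $L_{j^+}+(t-z)L_{j^-}\subset L_{j^0}$.
So a $C_I$-linear map $M\to L$ is a morphism $M\to\Res L$ if and only if its $C_J$-linear extension is a morphism $\Ind M\to L$.

Let $\tau\colon\widetilde M\to M$ take the coefficient of $z^{m-1}$ in the basis $1,z,\dots,z^{m-1}$.
The form $(c,c')\mapsto\tau(cc')$ on $C_J$ is perfect over $C_I$.
Hence $\psi\mapsto\tau\psi$ is a bijection $\Hom_{C_J}(L,\widetilde M)\to\Hom_{C_I}(L,M)$.
For the same reason, if $A\in\Gamma_I$, then $\psi(L_A)\subset\widetilde M_A$ is equivalent to $\tau\psi(L_A)\subset M_A$.
Assume these inclusions.
We must check that $\psi$ also preserves the lattices in row $i+1$.

For $0\le r<m$, the $z$-degree of $(t^r-z^r)/(t-z)$ is less than $m-1$.
Since $\tau(\pi'(t))=1$, we get
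\[
\tau(z^r\pi'(t))=t^r\tau(\pi'(t))-\pi(t)\,\tau\Bigl(\frac{t^r-z^r}{t-z}\Bigr)=t^r.
\]
Let $v\in L_{j^0}\subset L_{j^-}$, and represent $\psi(v)$ by $u(z)\in M_{j^-}[z]$ of degree less than $m$.
Then $u(t)=\tau\psi(\pi'(t)v)$.
This lies in $M_{j^+}$, because $\pi'(t)v\in L_{j^+}$.
Now apply \eqref{eq:crit}.
\end{proof}

\begin{Proposition}\label{prop:flag}
Let $b_0>\dots>b_{m-1}$ be the numbers $x(i+1),\dots,x(k)$.
Let $x_r$ be the coset for $J$ which is contained in $x$ and has $x_r(i+1)=b_r$.
Then $\Ind\Delta_x$ has a $\Delta$-flag with factors $\Delta_{x_0},\dots,\Delta_{x_{m-1}}$, listed from the top.
\end{Proposition}
\begin{proof}
Here $N=\C[z]/(z^m)$, and each $N_A$ is an ideal of $N[t]$.
With $c=\#\{r\mid b_r>j\}$, we have
\[
N_{j^0}=t^{h_x(j^-)}(t^c,t-z)=t^{h_x(j^-)}(z^c,t-z).
\]
Put $g_{A,r}=t^{h_x(A)}$ for $A\in\Gamma_I$.
Put $g_{j^0,r}=t^{h_x(j^-)}(t-z)$ if $b_r>j$, and $g_{j^0,r}=t^{h_x(j^-)}$ otherwise.
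The elements $z^rg_{A,r}$ with $0\le r<m$ form a $\C[t]$-basis of $N_A$, and $g_{A,r}\equiv t^{h_{x_r}(A)}$ modulo $z$.
Moreover, $z^rg_{A,r}(t_1)g_{B,r}(t_2)\in N_{A,B}$.
By induction on $r$ and Lemma~\ref{lem:exact}, $z^rN$ is a system with the induced lattices, and $z^rN\to z^rN/z^{r+1}N=\Delta_{x_r}$ is a deflation.
\end{proof}

Put $I_\rho=\{0,\dots,n\}$.
Adding one row at a time, we obtain exact biadjoint functors $\Res\colon\cL_{I_\rho}^\Delta\to\cL_I^\Delta$ and $\Ind\colon\cL_I^\Delta\to\cL_{I_\rho}^\Delta$.
They act on the factors of flags in the same way as $T_\rho^\lambda$ and $T_\lambda^\rho$.
Let $\theta_{s_i}$ be the functor $\Ind\Res$ for $I=I_\rho\setminus\{i\}$.
If $xs>x$, we have an exact sequence
\begin{equation}\label{eq:theta}
0\to\Delta_x\to\theta_s\Delta_x\to\Delta_{xs}\to0.
\end{equation}

\section{First extension groups}\label{sec:ext}
We first compare $\cL_I^\Delta$ with $\cO_\lambda$.
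The next lemma is the reason for using two variables.

\begin{Lemma}\label{lem:proj}
The system $\Delta_e$ is projective in $\cL_{I_\rho}^\Delta$.
\end{Lemma}
\begin{proof}
It suffices to split any exact sequence $0\to\Delta_y\to E\to\Delta_e\to0$.
Let $\epsilon\in E$ span $\Delta_y$, and let $v\in E$ lift $1\in\Delta_e$.
Note that $h_e(i,j)=\max(i-j,0)$.
So for a diagonal point $A=(a,a)$, we have
\[
E_A=\C[t](v+\phi_A\epsilon)+t^{h_y(A)}\C[t]\epsilon,\qquad\phi_A\in\C[t],\quad\deg\phi_A<h_y(A).
\]
Let $A,B$ be diagonal points, possibly equal, with $h_y(A),h_y(B)>0$.
By exactness, $E_{A,B}$ contains an element $v+u(t_1,t_2)\epsilon$.
Then $u\equiv\phi_A(t_1)$ modulo $t_1^{h_y(A)}$ and $u\equiv\phi_B(t_2)$ modulo $t_2^{h_y(B)}$.
By the bounds on the degrees, $\phi_A(t_1)=\phi_B(t_2)$.
Hence all these polynomials are one and the same constant.
If $h_y(A)=0$, then $E_A=E[t]$.
So after changing $v$, we may assume that $v\in E_{(a,a)}$ for all $a$.

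By Lemma~\ref{lem:basic} (3), $t^av\in\pi_{0,a}E[t]$.
Comparing degrees, we get $t^av=\pi_{0,a}v$ for all $a$.
Thus every $z_a$ kills $v$.
Lemma~\ref{lem:basic} (2) now gives $t^{\max(i-j,0)}v\in E_{(i,j)}$.
Therefore $1\mapsto v$ is a splitting.
\end{proof}

\begin{Theorem}\label{thm:equiv}
There is an exact equivalence $\Psi$ from $\cL_I^\Delta$ to the category of modules in $\cO_\lambda$ with a Verma flag.
It sends $\Delta_x$ to $M(x\lambda)$, and it identifies the extension groups of $\cL_I^\Delta$ with those of $\cO$.
\end{Theorem}
\begin{proof}
For $\uw=(r_1,\dots,r_m)$, put $\cP_\uw=\Res\theta_{r_m}\cdots\theta_{r_1}\Delta_e$.
Its underlying $C_I$-module is $\mathbb VP_\uw$.
It is projective in $\cL_I^\Delta$, by Lemma~\ref{lem:proj} and because the functors have exact right adjoints.
If $\uw$ is a reduced word for $x$, then \eqref{eq:theta} gives a deflation $\cP_\uw\to\Delta_x$ with kernel in $\cL_I^\Delta$.
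Let $\cP$ be the sum of the $\cP_\uw$ over the fixed reduced words.
By the horseshoe lemma, every object of $\cL_I^\Delta$ has a resolution by finite sums of summands of $\cP$.

For $I=I_\rho$, both $\Hom(\Delta_e,\Delta_y)$ and $\Hom(M(\rho),M(y\rho))$ have dimension $\delta_{e,y}$.
The translation functors on the two sides act on flags by the same rules.
Hence adjunction and projectivity give, for any $I$,
\begin{equation}\label{eq:count}
\dim\Hom(\cP_\uw,\Delta_x)=\dim\Hom(P_\uw,M(x\lambda)).
\end{equation}
The flags of $\cP$ and $P$ have the same labels, so $\dim\End(\cP)=\dim\End(P)$.
By Theorem~\ref{thm:soergel}, the inclusion $\End(\cP)\subset\End_{C_I}(\mathbb VP)\simeq\End(P)$ is therefore an equality.

Identify $\cO_\lambda$ with the category of finite-dimensional right $\End(P)$-modules, and put $\Psi=\Hom(\cP,-)$.
This functor is exact.
It is fully faithful on the summands of $\cP$ and sends them to projective modules.
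Using the resolutions above, we see that it is fully faithful and preserves all extension groups.

The empty word gives $\Psi\Delta_e=M(\lambda)$.
The identity map of $\C$ is a morphism $\Delta_x\to\Delta_e$, and it embeds $\Psi\Delta_x$ in $M(\lambda)$.
By \eqref{eq:count}, $\Psi\Delta_x$ has the character of $M(x\lambda)$.
So it contains a highest weight vector of weight $x\lambda-\rho$.
This vector generates the submodule $M(x\lambda)$ of $M(\lambda)$, and hence $\Psi\Delta_x=M(x\lambda)$.
Since $\Psi$ preserves $\Ext^1$, every module with a Verma flag is in its essential image.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:equiv}, we have to classify the exact sequences $0\to\Delta_y\to E\to\Delta_x\to0$.
Identify $E$ with $\C[\epsilon]/(\epsilon^2)$, so that $\epsilon$ spans $\Delta_y$ and $1$ lifts $1\in\Delta_x$.
Then $C_I$ acts through an algebra homomorphism $\chi\colon C_I\to E$.
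Exactness on the lattices means that
\begin{equation}\label{eq:EA}
E_A=\C[t]g_A+\epsilon t^{h_y(A)}\C[t],\qquad g_A=t^{h_x(A)}\Bigl(1+\epsilon\sum_{p>D(A)}f_p(A)t^{-p}\Bigr),
\end{equation}
for unique scalars $f_p(A)$ which vanish for $p>h_x(A)$.
Since $h_x\ge h_y$, each $E_A$ is an ideal of $E[t]$.
In particular, the $f_p$ do not depend on the lift of $1$.

Consider any ideals of the form \eqref{eq:EA}.
Then $E_{A,B}$ contains $g_A(t_1)g_B(t_2)$.
So exactness on $E_{A,B}$ is automatic, and
\[
\ov E_{A,B}=\C[t]g_Ag_B+\epsilon t^{h_y(A)+h_y(B)}\C[t].
\]
Let $Q=(i,k;j,l)$.
Since $m_y(Q)\ge0$, condition (L2) for $Q$ is equivalent to
\[
g_{(i,l)}g_{(k,j)}-t^{m_x(Q)}g_{(i,j)}g_{(k,l)}\in\epsilon t^{h_y(i,j)+h_y(k,l)}\C[t].
\]
Extend each $f_p$ by zero to $\Gamma_I$.
The left hand side is
\[
\epsilon\sum_p\bigl(f_p(i,l)+f_p(k,j)-f_p(i,j)-f_p(k,l)\bigr)t^{h_x(i,l)+h_x(k,j)-p}.
\]
So (L2) says that the coefficient vanishes for every $p>\wt(Q)$.
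This is \eqref{eq:rel}.
Condition (L1) says that $f_p$ vanishes on row $0$, row $n$ and column $n$, and that $\chi(\pi_{0,i})=g_{(i,0)}$.
Hence $f_p\in F_p(x,y)$.
Moreover, the $f_p$ determine $\chi$, and therefore the extension.

Conversely, let $f_p\in F_p(x,y)$ be given for all $p$.
The rectangle $(0,i;j,n)$ has weight $h_x(i,j)$.
So $f_p(A)=0$ for $p>h_x(A)$, and $g_A$ is a polynomial.
For consecutive $i<k$ in $I$, the rectangle $(i,k;0,n)$ has weight $k-i$.
So $f_p(k,0)=f_p(i,0)$ for $p>k-i$, and
\[
t^{k-i}\Bigl(1+\epsilon\sum_p\bigl(f_p(k,0)-f_p(i,0)\bigr)t^{-p}\Bigr)
\]
is a monic polynomial.
The product of these polynomials is $t^n$.
Sending $\pi_{i,k}$ to this polynomial defines a homomorphism $\chi$ with $\chi(\pi_{0,i})=g_{(i,0)}$.
Now \eqref{eq:EA} defines an extension of systems.
The Baer sum adds the functions $f_p$, and pushout along a scalar rescales them.
This proves (1).

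Pulling back to $\Delta_{x'}$ multiplies $g_A$ by $t^{h_{x'}(A)-h_x(A)}$.
Pushing out to $\Delta_{y'}$ reduces it modulo $\epsilon t^{h_{y'}(A)}$.
Together these operations keep exactly the terms with $p>h_{x'}(A)-h_{y'}(A)$.
This proves (2).

Finally, put $\deg t=\deg z_a=2$.
The systems $\Delta_x$ and $\cP$ are graded, and $\Psi\Delta_x$ is a graded submodule of $\Psi\Delta_e$.
The extension attached to an element of $F_p(x,y)$ is a graded system with $\deg\epsilon=2p$.
So its image under $\Psi$ has degree $2p$.
With \eqref{eq:KM}, this proves (3).
\end{proof}

\begin{Remark}\label{rem:sing}
Let $n=4$ and $I=\{0,2,4\}$.
Then $F_1(w_0,e)$ and $F_2(w_0,e)$ are both one-dimensional, so $\dim\Ext^1(M(w_0\lambda),M(\lambda))=2$.
The singular case of \cite[Lemma~2.1]{Abe} would give $1$, which accounts only for $F_1$.
The value $2$ can be checked independently.
Embedding $M(\lambda)$ in the projective cover of $M(w_0\lambda)$ identifies this group with the socle of $C_I/\operatorname{soc}C_I$.
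Its dimension is the minimal number of generators of the algebra $C_I=H^*(\mathrm{Gr}(2,4))$.
Below we use \cite{Abe} only for regular weights.
\end{Remark}

\section{Dimensions}\label{sec:size}
The function $D$ vanishes on the four sides of the grid.
It changes by at most $1$ between horizontal neighbours and, for regular $\lambda$, between vertical neighbours.

\begin{Lemma}\label{lem:const}
Let $f\in F_p(x,y)$.
Then $f$ takes equal values at horizontal neighbours in its domain.
If $\lambda$ is regular and $p\ge2$, the same holds for vertical neighbours, and $f$ vanishes on column $0$.
\end{Lemma}
\begin{proof}
One of the rectangles $(0,i;j-1,j)$ and $(i,n;j-1,j)$ has $m_x=0$.
Its weight is $D(i,j-1)$ or $D(i,j)$.
This gives the first claim.
For regular $\lambda$, the rectangle $(i-1,i;0,n)$ has weight $1$, so $f$ vanishes on column $0$ if $p\ge2$.
Now argue in the same way with $(i-1,i;0,j)$ and $(i-1,i;j,n)$.
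\end{proof}

Call a rectangle \emph{proper} if $i<k$ and $j<l$.
The other rectangles give trivial relations.
Suppose that $A$ is an interior point with $D(A)<p$, and that no proper rectangle of weight less than $p$ has $A$ as a corner.
Then the indicator function of $A$ belongs to $F_p(x,y)$.

\begin{Proposition}\label{prop:range}
Let $\lambda$ be regular and $p\ge2$.
There is a pair $x\ge y$ with $F_p(x,y)\ne0$ if and only if $n\ge2p+2$.
\end{Proposition}
\begin{proof}
Let $n\le2p+1$.
Every point $A$ is at distance at most $p$ from row $0$ or row $n$, and the points strictly between have $D<p$.
So $f(A)=0$ by Lemma~\ref{lem:const}.

Let $n\ge2m$, where $m=p+1$.
Take $y=s_m$ and $x=ws_m$, where $w$ is the longest element of $S_{2m}\subset S_n$.
The point $A=(m,m)$ has $D(A)=p-1$.
Moreover, $x$ fixes $m$ and $m+1$, while $y$ exchanges them.
By \eqref{eq:wt}, every proper rectangle with corner $A$ has weight at least $D(A)+1=p$.
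\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:size}]
(1) Start at a point in the domain of $f\in F_p(x,y)$ and move to the right.
We either reach column $n$ inside the domain, or leave the domain from a point with $D=p-1$.
By Lemma~\ref{lem:const}, $f$ is determined by its values at the points $(i,j)$ with $0<i<n$, $j<n$ and $D(i,j)=p-1$.
Now sum over $p$.

(2) For $1\le c\le r$, put $\alpha_c=c+1$, $\mu_c=r+2c$ and $\beta_c=3r+1+c$.
Consider the involutions
\[
y=\prod_c(\alpha_c\ \,\mu_c)(\beta_c\ \,\mu_c+1),\qquad x=(1\ \,n)\prod_c(\alpha_c\ \,\mu_c+1)(\beta_c\ \,\mu_c).
\]
Then $D$ is the sum of the indicator functions of the interior of the grid, of the segments $\{(i,\mu_c)\mid\alpha_c\le i<\beta_c\}$, and of their transposes.
In particular, $x\ge y$.
Let $A=(\mu_a+1,\mu_b+1)$ with $1\le a,b<r$, so that $D(A)=1$.

Suppose that a proper rectangle $Q=(i,k;j,l)$ of weight at most $1$ has $A$ as a corner.
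By \eqref{eq:wt}, all its corners have $D\le1$, the corner opposite to $A$ has $D=0$, and $m_x(Q)=0$ or $m_y(Q)=0$.
The opposite corner thus lies on a side of the grid.
By transposing, we may assume that it lies in row $0$ or row $n$.
Both horizontal neighbours of $A$ have $D=2$, so $l-j\ge2$.
Hence $(j,l]$ contains $\mu_c$ and $\mu_c+1$ for $c=b$ or $c=b+1$.
Also, $(i,k]$ contains $\alpha_c$ or $\beta_c$.
This gives $m_x(Q)>0$ and $m_y(Q)>0$, a contradiction.
So the indicator functions of all $(r-1)^2$ points $A$ belong to $F_2(x,y)$.

(3) Take $\lambda$ regular.
Call a zero $(k,l)$ of $D$ \emph{free} if $m_x(i,k;j,l)>0$ for every zero $(i,j)$ of $D$ with $i<k$ and $j<l$.
A zero which is not free is the last corner of a proper rectangle of weight $0$.
So $f\in F_1(x,y)$ is determined, in lexicographic order, by its values at the free points.
Thus $d_{y,x}$ is at most the number of free points.

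We count them by a bisection argument like that of Wilber~\cite{Wil} for search trees.
A \emph{link} is a pair of free points in the same row with no free point between them.
The number of free points exceeds the number of links by at most $n+1$.
Bisect the set of columns repeatedly, in $\lceil\log_2(n+1)\rceil$ rounds.
Assign each link to the interval $H$ whose bisection separates its ends.
Each row has at most one link assigned to $H$.
Suppose that rows $i<k$ both have one.
Applying the definition of a free point to the left end in row $i$ and the right end in row $k$, we find $a\in(i,k]$ with $x(a)\in H\setminus\{\min H\}$.
So at most $\#H$ links are assigned to $H$.
Each round therefore accounts for at most $n+1$ links.
\end{proof}

\section{The Gabber-Joseph conjecture}\label{sec:GJ}
In this section $\mathfrak g$ is any semisimple Lie algebra and $\lambda$ is regular.
Put $M(x)=M(x\lambda)$ and $V(x,y)=V_\lambda(x,y)$, and let $L(x)$ be the simple quotient of $M(x)$.
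We use the following facts from \cite[Theorem~1.1, Lemma~2.1 and the erratum]{Abe}.
For $x\ge y$, we have $\dim V(x,y)\le d_{y,x}$ and
\begin{equation}\label{eq:abe}
\dim\Ext^1(M(x),M(y))=\dim V(x,y)+\dim\Hom(M(x),M(e)/M(y)).
\end{equation}
Moreover, $\dim V(x,e)=\#\{s\in S\mid s\le x\}$, and $\dim V(xs,ys)=\dim V(x,y)$ if $xs>x$ and $ys>y$.

We also use the recursion for $R$-polynomials; see \cite[Section~2]{BGL}.
Let $r\in S$ and $wr>w$, with $y\le wr$.
If $yr<y$, then $d_{y,wr}=d_{yr,w}$.
If $yr>y$, then $d_{y,wr}$ equals $d_{y,w}$ when $yr\le w$, and equals $d_{y,w}+1$ otherwise.

\begin{Lemma}\label{lem:BD}
Let $\mathfrak g$ have type $B_3$, $C_3$ or $D_4$.
In rank $3$, let $s$ be the end node on the double bond, and in type $D_4$ let $s$ be the central node.
Put $x=w_0s$.
Then $\dim\Ext^1(M(x),M(s))>d_{s,x}$.
\end{Lemma}
\begin{proof}
Let $W'$ be the subgroup generated by $S\setminus\{s\}$, with longest element $w'$.
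There is a reduced product $x=uw'$.
In rank $3$, we have $u=asbas$, where $a$ is the middle node and $b$ the remaining one.
In type $D_4$, we have $u=abcsabcs$, where $a,b,c$ are the end nodes.
In both cases, $sr\le u$ for every $r\in S\setminus\{s\}$, and every simple reflection occurs in $us$.
Hence $d_{s,x}=d_{s,u}=d_{e,us}=\#S$.
We also have $\dim V(x,s)\ge\dim V(u,s)=\dim V(us,e)=\#S$.
By \eqref{eq:abe}, it suffices to show that $L(x)$ embeds in $M(e)/M(s)$.

Consider type $D_4$.
By \cite[Section~2.3]{KMM2}, if $L(w)$ embeds in $M(e)/M(s)$, then $w_0w$ has a unique reduced expression, and this begins and ends with $s$.
Since the Dynkin diagram is a simply laced tree, $w_0w=s$.

In rank $3$, realize $W$ as signed permutations, so that $W'=S_3$.
Then $w\le x$ if and only if $w$ has at most two negative entries.
The Carrell-Peterson criterion~\cite{CP} says that the Kazhdan-Lusztig polynomial $P_{v,x}$ is $1$ if and only if, for each $w\in[v,x]$, exactly $\ell(x)=8$ of the nine reflections $r$ satisfy $rw\le x$.
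If $w$ has one or two negative entries, exactly one reflection makes all entries negative.
If $w=e$, none does.
So $P_{s,x}=1\ne P_{e,x}$.
The multiplicity of $L(x)$ in $M(e)/M(s)$ is $P_{e,x}(1)-P_{s,x}(1)$, which is therefore positive.

Both $M(e)/M(s)$ and $L(x)=M(x)/M(w_0)$ are induced from one-dimensional modules of the same parabolic subalgebra.
So both are free of rank one over the enveloping algebra of the opposite nilradical, which is a domain.
Consequently every proper quotient of $M(e)/M(s)$ has smaller Gelfand-Kirillov dimension than $L(x)$.
Hence the composition factor $L(x)$ is a submodule.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:GJ}]
By \cite[Proposition~4.2.1]{RSW}, $\Ext^i(M(x),M(y))$ is the compactly supported cohomology of the open Richardson variety of $(y,x)$ in degree $\ell(x)-\ell(y)+i$.
So $\dim\Ext^1$ is unchanged on passing to a standard Levi subalgebra whose Weyl group contains $x$ and $y$.
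By the K\"unneth formula, it is additive over the simple ideals.
The number $d_{y,x}$ has the same two properties.
Hence we may assume that $\mathfrak g$ is simple.

In type $A_{n-1}$, Theorem~\ref{thm:main} and Proposition~\ref{prop:range} show that equality holds for all pairs if and only if $n\le5$.
In rank two, Verma modules are multiplicity free, so the last term of \eqref{eq:abe} vanishes.
Then $\dim\Ext^1\le d_{y,x}$, and \eqref{eq:KM} gives equality.
Every remaining Dynkin diagram contains $B_3$, $C_3$ or $D_4$, so Lemma~\ref{lem:BD} applies.
\end{proof}

\end{document}
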